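\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=22mm]{geometry}
\setlist[enumerate]{label=$(\alph*)$}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\SJT}{SJT}

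\newtheorem{proposition}{Proposition}[section]
\newtheorem{Lemma}[proposition]{Lemma}
\newtheorem*{TheoremN}{Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{TheoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\begin{document}

\title{Indecomposable Jordan types beyond Loewy length $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_r$ be an elementary abelian $p$-group of rank $r\geq 2$ and $k$ an algebraically closed field of characteristic $p$. We prove two restrictions on the constant Jordan type of a $kE_r$-module of arbitrary Loewy length. They imply the conjectures of Suslin and of Rickard, and the conjecture of Carlson, Friedlander and Pevtsova on the stable types $[1]^c[2]$. We then classify the stable constant Jordan types of indecomposable modules that have fewer than $p$ blocks or are of the form $[1]^c[2]^d$. For $p=2$ and $c\geq r-1$ we remove the hypothesis on the Loewy length from Bissinger's classification.
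\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and $E_r$ is an elementary abelian $p$-group of rank $r\geq 2$. Carlson, Friedlander and Pevtsova introduced modules of constant Jordan type and asked which types $[1]^{a_1}\cdots[p]^{a_p}$ occur \cite[9.1]{CFP}. The same question arises for \textsf{stable} types, where the blocks of length $p$ are omitted. For indecomposable modules of Loewy length $2$, Bissinger gave an answer in terms of the Tits form $q(x,y):=x^2+y^2-rxy$.

\begin{TheoremN}[{\cite[4.3]{Bi}}]
The constant Jordan types of the indecomposable $kE_r$-modules of Loewy length $2$ are the types $[1]^c[2]^d$ with $d\geq 1$, $c\geq r-1$ and $q(d,d+c)\leq 1$.
\end{TheoremN}

Much less is known once longer blocks are allowed. There are three conjectures, see \cite[\S 9]{CFP}, \cite{Be1} and \cite{Be2}.
\begin{itemize}
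\item (Suslin) If $2\leq j\leq p-1$ and $a_j\neq 0$, then $a_{j-1}\neq 0$ or $a_{j+1}\neq 0$.
\item (Rickard) If $1\leq j\leq p-1$ and $a_j=0$, then $p$ divides $a_{j+1}+\cdots+a_p$.
\item (Carlson--Friedlander--Pevtsova) If $p\geq 5$, the stable type $[1]^c[2]$ forces $c\geq r-1$.
\end{itemize}
Benson proved Rickard's conjecture for $j=1$ in \cite{Be2}. He also obtained restrictions on stable types with one block or of small dimension (see \cite{Be1}), and Baland \cite{Ba} studied those with two blocks. To our knowledge, all three conjectures have remained open. They follow from our first result, which extends the condition $c\geq r-1$ to all Loewy lengths.

\begin{TheoremA}
Let $M$ be a $kE_r$-module of constant Jordan type $[1]^{a_1}\cdots[p]^{a_p}$ and put $n_j:=a_{j+1}+\cdots+a_p$.
\begin{enumerate}
\item If $2\leq j\leq p-1$ and $a_j\neq 0$, then $a_{j-1}+a_{j+1}\geq r-1$.
\item If $1\leq j\leq p-1$ and $a_j<r-1$, then $p$ divides one of $n_j,n_j+1,\ldots,n_j+a_j$.
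\end{enumerate}
\end{TheoremA}

These restrictions are strong enough to give classifications. Let $\SJT$ be the set of non-empty types $[1]^{a_1}\cdots[p-1]^{a_{p-1}}$ such that
\[ a_j=0\quad\text{whenever}\quad 1\leq i<j<l\leq p-1\ \text{ and }\ a_i,a_l<r-1. \]

\begin{TheoremB}
Let $p\geq 3$. Every element of $\SJT$ is the stable constant Jordan type of an indecomposable $kE_r$-module. If $\lambda$ is a non-empty stable type that has fewer than $p$ blocks or is of the form $[1]^c[2]^d$, then the following are equivalent:
\begin{enumerate}
\item Some $kE_r$-module has stable constant Jordan type $\lambda$.
\item Some indecomposable $kE_r$-module has stable constant Jordan type $\lambda$.
\item $\lambda\in\SJT$.
\end{enumerate}
In particular, for $p\geq 5$ and $d\geq 1$, an indecomposable module of stable constant Jordan type $[1]^c[2]^d$ exists if and only if $c\geq r-1$.
\end{TheoremB}

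\noindent If we keep track of the blocks of length $p$ and allow decomposable modules, we get:

\begin{TheoremC}
Let $\lambda=[1]^{a_1}\cdots[\ell]^{a_\ell}$, with $\ell\leq p$ and $a_\ell\geq 1$, have fewer than $p$ blocks. Then $\lambda$ is the constant Jordan type of a $kE_r$-module if and only if $a_j\geq r-1$ for all $j<\ell$. The module can be chosen to have the equal kernels property, or the equal images property.
\end{TheoremC}

For $r=2$ and $p\geq 5$ the bound on the number of blocks in Theorems B and C is optimal. Finally, we turn to the Tits form. Bissinger \cite[4.4]{Bi} observed that for odd $p$ his theorem needs no assumption on the Loewy length. For $p=2$ modules of type $[1]^c[2]^d$ can have any Loewy length up to $r+1$. We show that the inequality persists.

\begin{TheoremD}
Let $p$ be any prime. Every indecomposable $kE_r$-module of constant Jordan type $[1]^c[2]^d$ satisfies $q(d,d+c)\leq 1$. For $d\geq 1$ and $c\geq r-1$, such a module exists if and only if $q(d,d+c)\leq 1$.
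\end{TheoremD}

To prove Theorem A we cut out of $M$ a vector bundle on $\PP^{r-1}$ whose fibres are $kE_r$-modules with blocks of length $\leq 2$. Part $(a)$ then comes from Artin's vanishing theorem and part $(b)$ from a trace computation. Indecomposable modules are produced by gluing graded modules. Theorem D is reduced to the results of \cite{Bi} on the Kronecker quiver.

\section{Preliminaries}

\subsection{Modules}

All modules are finite-dimensional. We write $kE_r=k[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p)$, and denote by $\fm$ the radical and by $V$ the span of the $x_i$. For $\alpha\in k^r\setminus\{0\}$ let $x_\alpha:=\sum_i\alpha_ix_i$. A module has \textsf{constant Jordan type} $[1]^{a_1}\cdots[p]^{a_p}$ if every $x_\alpha$ acts with exactly $a_j$ blocks of length $j$, for all $j$. It has the \textsf{equal kernels} (\textsf{equal images}) \textsf{property} if all $x_\alpha$ have the same kernel (image).

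Constant Jordan type is inherited by direct summands and by the Heller shifts $\Omega^{\pm1}$, see \cite[1.8, 3.7]{CFP}. On stable types, $\Omega^{\pm 1}$ replaces $[j]$ by $[p-j]$.

We let the $x_i$ act on tensor products by the Leibniz rule and on spaces of linear maps by commutators. For this Hopf structure each $k[x_\alpha]$ is a Hopf subalgebra of $kE_r$.

\subsection{Bundles of modules}

Let $\PP:=\PP^{r-1}$, with coordinates $Y_1,\ldots,Y_r$. An \textsf{$E_r$-bundle} is a vector bundle $\cN$ on $\PP$ with an $\cO$-linear action of $kE_r$. The line bundles $\cO(n)$ carry the trivial action. Following Friedlander and Pevtsova (see \cite[\S 2]{BP}), we consider
\[ \theta:=\sum_iY_ix_i\colon\cN\to\cN(1). \]
On the fibre at $[\alpha]$ this is $x_\alpha$, up to a scalar. We regard $\im\theta^i$ as a subsheaf of $\cN$, namely the image of $\cN(-i)$.

Let $M$ have constant Jordan type. Kernels and images of maps of constant rank are subbundles, and their formation commutes with passing to fibres. Hence $\ker\theta^i$, $\im\theta^i$ and their sums and intersections are $E_r$-subbundles of $M\otimes\cO$, with the expected fibres.

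\begin{Definition}
An $E_r$-bundle $\cN$ has \textsf{type} $[1]^c[2]^d$ if, for every $\alpha$, the element $x_\alpha$ has this Jordan type on the fibre at $[\alpha]$. In that case we put
\[ \cK:=\ker\theta,\qquad \cS:=\im\theta,\qquad \cT:=\cN/\cK,\qquad \cC:=\cK/\cS. \]
\end{Definition}

These are $E_r$-bundles of ranks $c+d$, $d$, $d$ and $c$, on which $\theta$ vanishes. Moreover, $\theta$ induces an isomorphism of $E_r$-bundles $\bar\theta\colon\cT\to\cS(1)$.

\begin{Lemma}\label{Subquotients}
Let $M$ have constant Jordan type $[1]^{a_1}\cdots[p]^{a_p}$ and consider $\theta$ on $M\otimes\cO$.
\begin{enumerate}
\item For $1\leq j\leq p-1$, the bundle $\im\theta^{j-1}/\im\theta^{j+1}$ has type $[1]^{a_j}[2]^{n_j}$.
\item For $2\leq j\leq p-1$, the bundle
\[ \cN:=\ker\theta^j\big/\big(\ker\theta^{j-2}+(\ker\theta^j\cap\im\theta^2)\big) \]
has type $[1]^{a_{j-1}+a_{j+1}}[2]^{a_j}$ and satisfies $\fm\cN\subseteq\cK$.
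\end{enumerate}
\end{Lemma}

\begin{proof}
The types are computed block by block. In $(a)$, a block $[i]$ contributes $[1]$ if $i=j$, contributes $[2]$ if $i>j$, and contributes nothing otherwise. In $(b)$, it contributes $[1]$ if $i=j\pm1$, contributes $[2]$ if $i=j$, and contributes nothing otherwise.

For the last assertion let $u_0\in\ker x_\alpha^j$. Since $\ker\theta^j$ is a subbundle, there is a regular $M$-valued function $u$ on a neighbourhood of $\alpha$ in $k^r$ with $u(\alpha)=u_0$ and $x_\beta^ju(\beta)=0$ for all $\beta$. The $x_i$ commute, so differentiating with respect to $\beta_i$ gives
\[ jx_\alpha^{j-1}x_iu_0+x_\alpha^j(\partial_iu)(\alpha)=0. \]
As $j<p$, we may put $w:=j^{-1}x_\alpha(\partial_iu)(\alpha)$. Then $x_iu_0+w\in\ker x_\alpha^{j-1}$. Since $x_iu_0\in\ker x_\alpha^j$, we also have $w\in\ker x_\alpha^j\cap\im x_\alpha$. Therefore
\[ x_\alpha x_iu_0\in\ker x_\alpha^{j-2}+(\ker x_\alpha^j\cap\im x_\alpha^2), \]
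that is, $\theta x_i=0$ on $\cN$.
\end{proof}

\section{Restrictions on Jordan types}

\subsection{Neighbouring blocks}

We compare the cohomology of a projective bundle with that of an affine variety. This idea comes from the work of Fulton and Lazarsfeld on degeneracy loci \cite{FL}, \cite[\S 2]{La}. We have no ampleness hypothesis, and the required dimension estimate comes from the commutativity of $kE_r$.

We use two facts on \'etale cohomology with coefficients in $\ZZ/l$, for a prime $l\neq p$ (see \cite[Chapter VI]{Mi}). A locally trivial bundle of affine spaces induces an isomorphism in cohomology. An affine variety $Z$ has $H^i(Z,\ZZ/l)=0$ for $i>\dim Z$ (Artin's theorem).

\begin{proposition}\label{Neighbours}
Let $\cN$ be an $E_r$-bundle of type $[1]^c[2]^d$ with $d\geq 1$ and $\fm\cN\subseteq\cK$. Then $c\geq r-1$.
\end{proposition}

\begin{proof}
We have $x_i\theta=\theta x_i=0$, so $\fm\cS=0$ and each $x_i$ induces a map $\cN/\cS\to\cK$. We write $N,K,S,T$ for the fibres of $\cN,\cK,\cS,\cT$ at $[\alpha]$, and $[v]$ for the line spanned by a non-zero vector $v$. Consider the irreducible varieties
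\begin{align*}
P&:=\{([\alpha],[\bar v])\mid \bar v\in T\setminus\{0\}\},\\
B&:=\{([\alpha],[\bar v],[\bar\xi])\mid \bar v\in T,\ \bar\xi\in S^*,\ \bar\xi(x_\alpha\bar v)\neq0\},\\
U&:=\{([\alpha],[v],[\xi])\mid v\in N/S,\ \xi\in K^*,\ \xi(x_\alpha v)\neq0\},\\
W&:=\{([\alpha],[\mu])\in\PP\times\PP\mid \textstyle\sum_i\alpha_i\mu_i\neq0\}.
\end{align*}
The variety $P$ is smooth and projective of dimension $e:=r+d-2$. The natural maps $U\to B\to P$ are locally trivial bundles of affine spaces, with fibres of dimension $2c$ and $d-1$. In particular, $\dim B=2e-(r-1)$.

The variety $W$ is affine, being the complement of an ample divisor. The morphism $B\to\PP$ is affine, because it is locally trivial and its fibre is the complement of an ample divisor in $\PP^{d-1}\times\PP^{d-1}$. Hence $B\times_\PP W$ is affine. Setting $\mu_i:=\xi(x_iv)$ defines a morphism
\[ \Phi\colon U\to B\times_\PP W \]
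over $B$. Let $Z$ be the closure of its image. The isomorphism $H^{2e}(P,\ZZ/l)\to H^{2e}(U,\ZZ/l)$ of non-zero groups factors through $H^{2e}(Z,\ZZ/l)$. Artin's theorem yields
\[ (\ast)\qquad \dim Z\geq 2e. \]

We claim that every non-empty fibre of $\Phi$ has dimension $\geq c$. Fix $([\alpha],[v],[\xi])\in U$. The points of $U$ with the same image in $B$ correspond to the pairs $(v',\xi')$ with $v'\in v+K/S$ and $\xi'\in\xi+(K/S)^*$. Let $\rho$ be the dimension of the subspace $\fm v\subseteq K/S$.

Every $v'\in v+\fm v$ has the form $gv$ with $g\in1+\fm$. Let $\eta\in(K/S)^*$ vanish on $\fm v$ and put $\xi':=\xi\circ g^{-1}+\eta$. Then $\xi'$ agrees with $\xi$ on $S$, and
\[ \xi'(x_iv')=\xi(g^{-1}x_igv)+\eta(x_igv)=\xi(x_iv). \]
So $(v',\xi')$ lies in the same fibre of $\Phi$ as $(v,\xi)$. There is a $\rho$-dimensional family of vectors $v'$, and for each of them a $(c-\rho)$-dimensional family of forms $\xi'$. This proves the claim.

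It follows that $\dim Z\leq\dim U-c=2e-(r-1)+c$. Now $(\ast)$ gives $c\geq r-1$.
\end{proof}

\subsection{A congruence}

Let $\varepsilon_1,\ldots,\varepsilon_r\in V^*$ be dual to the $x_i$. For an $E_r$-bundle $\cF$ we have the Koszul complex of sheaves
\[ \sA(\cF):=\Lambda^\bullet V^*\otimes\cF,\qquad \partial(\eta\otimes f):=\sum_i(\varepsilon_i\wedge\eta)\otimes x_if. \]
Let $\iota$ be contraction with $\sum_iY_ix_i$. Then $\iota\partial+\partial\iota=\theta$. The exterior powers of the Euler sequence read
\[ 0\to\Omega^i_\PP(i)\to\Lambda^iV^*\otimes\cO\stackrel{\iota}{\to}\Omega_\PP^{i-1}(i)\to0. \]
Suppose that $\theta$ vanishes on $\cF$. Then $\sB(\cF):=\ker\iota=\bigoplus_i\Omega_\PP^i(i)\otimes\cF$ is a subcomplex of $\sA(\cF)$, and we get an exact sequence of complexes
\begin{equation}\label{Gysin}
0\to\sB(\cF)\to\sA(\cF)\stackrel{\iota}{\to}\sB(\cF(1))[-1]\to0.
\end{equation}
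For such $\cF$ we denote by $\sH^n(\cF):=\mathbb{H}^n(\PP,\sB(\cF))$ the hypercohomology. Thus $\sH^0(\cF)$ consists of the global sections annihilated by $\fm$. Since $\sB$ is an exact functor, short exact sequences give long exact sequences.

The exterior product is a chain map $\sB(\cF)\otimes\sB(\cG)\to\sB(\cF\otimes\cG)$. It induces cup products
\[ \sH^m(\cF)\otimes\sH^n(\cG)\to\sH^{m+n}(\cF\otimes\cG). \]
They are natural, associative, graded commutative, and compatible with connecting homomorphisms up to sign.

Let $\delta\colon\sH^{n}(\cF(1))\to\sH^{n+2}(\cF)$ be the connecting homomorphism of \eqref{Gysin}, and put $h:=\delta(1)\in\sH^2(\cO(-1))$.

\begin{Lemma}\label{Hyperplane}
Up to sign, $\delta$ is multiplication by $h$. Moreover, $h^m\neq0$ for $1\leq m\leq r-1$.
\end{Lemma}

\begin{proof}
Since $\iota$ is a derivation, multiplication by $\sB(\cF(1))$ maps the sequence \eqref{Gysin} for $\cO(-1)$ to the one for $\cF$. This gives the first assertion.

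For $\cF=\cO(-m)$ all differentials vanish, so $H^m(\PP,\Omega^m_\PP)$ is a direct summand of $\sH^{2m}(\cO(-m))$. On these summands $\delta$ is, up to sign, the connecting map $H^{m-1}(\PP,\Omega_\PP^{m-1})\to H^m(\PP,\Omega_\PP^m)$ of
\[ 0\to\Omega_\PP^m\to\Lambda^mV^*\otimes\cO(-m)\to\Omega_\PP^{m-1}\to0. \]
For $1\leq m\leq r-1$ the bundle $\cO(-m)$ has no cohomology, so this map is bijective.
\end{proof}

\begin{Lemma}\label{Factorization}
Let $\cN$ be an $E_r$-bundle of type $[1]^c[2]^d$. There are classes
\[ \varphi\in\sH^1(\cHom(\cT,\cC)),\qquad\psi\in\sH^1(\cHom(\cC,\cT(-1))) \]
with $\psi\circ\varphi=h\cdot\id_\cT$. Here $\circ$ denotes the cup product followed by composition.
\end{Lemma}

\begin{proof}
Put $\cF:=\cHom(\cT,\cK)$. Let $\kappa\in\sH^0(\cF(1))$ be the composite of $\bar\theta$ with the inclusion $\cS(1)\subseteq\cK(1)$. We first show that $h\kappa=0$.

Apply $\sA$ to the exact sequence
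\[ 0\to\cF\to\cHom(\cT,\cN)\to\cHom(\cT,\cT)\to0. \]
The connecting homomorphism sends $\id_\cT$ to a class $\gamma\in\mathbb{H}^1(\PP,\sA(\cF))$. Choose $\cO$-linear splittings $\sigma_a$ of $\cN\to\cT$ on an affine open cover. Up to signs, $\gamma$ is represented by the \v{C}ech cocycle with components $\sigma_a-\sigma_b$ in $\cF$ and $\partial\sigma_a$ in $V^*\otimes\cF$. The map $\iota$ annihilates the first components. Since $\theta$ vanishes on $\cT$, it sends $\partial\sigma_a$ to $\theta\circ\sigma_a=\kappa$. Hence $\kappa=\pm\iota(\gamma)$, and $h\kappa=\pm\delta(\kappa)=0$.

The sequence $0\to\cS\to\cK\to\cC\to0$ induces an exact sequence
\[ \sH^1(\cHom(\cT,\cC))\stackrel{\Delta}{\to}\sH^2(\cHom(\cT,\cS))\to\sH^2(\cF). \]
The second map sends $h\bar\theta$ to $h\kappa=0$, so $h\bar\theta=\Delta(\varphi)$ for some $\varphi$. Let $\psi'\in\sH^1(\cHom(\cC,\cS))$ be the image of $\id_\cC$ under the analogous connecting map. Then $\Delta(\varphi)=\Delta(\id_\cC\circ\varphi)=\pm\psi'\circ\varphi$, and we take $\psi:=\pm\bar\theta^{-1}\circ\psi'$.
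\end{proof}

The next argument is modelled on the computation of dimensions of exterior powers in tensor categories, as in \cite[\S 7]{De}.

\begin{proposition}\label{Congruence}
Let $\cN$ be an $E_r$-bundle of type $[1]^c[2]^d$ with $c<r-1$. Then $p$ divides $d(d+1)\cdots(d+c)$.
\end{proposition}

\begin{proof}
Put $m:=c+1$ and take $\varphi,\psi$ from Lemma \ref{Factorization}. We regard the cup power $\varphi^m$ as an element of $\sH^m(\cHom(\cT^{\otimes m},\cC^{\otimes m}))$, and $\psi^m$ similarly. A permutation $\pi\in\mathfrak{S}_m$ acts on $\cT^{\otimes m}$ and $\cC^{\otimes m}$ by automorphisms $\pi_\cT$ and $\pi_\cC$. Since $\varphi$ has degree $1$, graded commutativity gives
\[ \varphi^m\circ\pi_\cT=\sgn(\pi)\,\pi_\cC\circ\varphi^m. \]
The bundle $\cC$ has rank $<m$, so $\sum_\pi\sgn(\pi)\pi_\cC=0$. With $\Sigma:=\sum_\pi\pi_\cT$ we obtain $\varphi^m\circ\Sigma=0$. On the other hand, $\psi^m\circ\varphi^m=\pm(\psi\circ\varphi)^m=\pm h^m\cdot\id$. Therefore $h^m\cdot\Sigma=0$.

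The trace $\cHom(\cT^{\otimes m},\cT^{\otimes m})\to\cO$ is a morphism of $E_r$-bundles, so $h^m\cdot\operatorname{tr}(\Sigma)=0$. As $m\leq r-1$, Lemma \ref{Hyperplane} shows that $\operatorname{tr}(\Sigma)=0$ in $k$. A permutation with $s$ cycles has trace $d^s$. Summing over $\mathfrak{S}_m$ gives $\operatorname{tr}(\Sigma)=d(d+1)\cdots(d+m-1)$.
\end{proof}

\subsection{The Tits form in characteristic $2$}

In this subsection $p=2$ and $r\geq3$. We put $\omega:=\frac{r+\sqrt{r^2-4}}{2}$, so that $q(a,b)=(b-\omega a)(b-\omega^{-1}a)$.

A representation $X=(X_1,X_2)$ of the Kronecker quiver $\Gamma_r$ consists of linear maps $x_1,\ldots,x_r\colon X_1\to X_2$. Let $d_X$ be the maximal rank of the $x_\alpha$. The function
\[ f(X):=\dim_kX-(1+\omega)d_X \]
is additive on direct sums and invariant under duality. We need the following facts.
\begin{enumerate}[label=(\roman*)]
\item If $X$ is regular, then $q(d_X,\dim_kX-d_X)\leq0$ by \cite[2.3, 2.8]{Bi}. Hence $f(X)\leq0$.
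\item Subrepresentations of preprojective representations are preprojective. If $X\neq0$ is preprojective, then all $x_\alpha$ are injective and $f(X)=\dim_kX_2-\omega\dim_kX_1>0$ (see \cite[\S 1, \S 3]{Bi}).
\item For a quiver without oriented cycles, the Tits form is $\leq1$ on the dimension vector of every indecomposable representation \cite{Ka}.
\end{enumerate}

\begin{Lemma}\label{Exterior}
Let $L:=(V,\Lambda^2V)$, where the $x_i$ act by exterior multiplication. Every quotient $X$ of a direct sum of copies of $L$ satisfies $\dim_kX_2\leq\frac{r-1}{2}\dim_kX_1$.
\end{Lemma}

\begin{proof}
The function $g(X):=\frac{r-1}{2}\dim_kX_1-\dim_kX_2$ is additive on exact sequences, and $g(L)=0$. The subrepresentations of $L$ on which $g$ is maximal are closed under sums, so the largest of them is stable under $\operatorname{GL}(V)$. Its first space is $0$ or $V$, and in the latter case it equals $L$. Hence $g\leq0$ on subrepresentations of $L$. By induction on $n$, the same holds for $L^n$. Thus $g\geq0$ on quotients of $L^n$.
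\end{proof}

\begin{proposition}\label{Tits}
Let $M$ be an indecomposable $kE_r$-module of Loewy length $\geq3$, and let $d$ be the maximal rank of the $x_\alpha$ on $M$. Then $\dim_kM<(1+\omega)d$.
\end{proposition}

\begin{proof}
We have $\Soc M\subsetneq\Rad M$. Put $s:=\dim_k\Rad M/\Soc M>0$ and consider the representations
\[ X:=(M/\Soc M,\ \Rad M)\quad\supseteq\quad Y:=(\Rad M/\Soc M,\ \Rad^2M). \]
Then $d_X=d$ and $\dim_kX=\dim_kM+s$, so we have to show $f(X)<s$. Write $X=P\oplus R\oplus I$ with $P$ preprojective, $R$ regular and $I$ preinjective. Replacing $M$ by $M^*$ replaces $X$ by its dual and preserves $s$. In view of (i), it therefore suffices to prove $f(P)<s/2$.

Since $x_\alpha^2=0$ for all $\alpha$, multiplication exhibits $Y$ as a quotient of $L\otimes_kM$. By Lemma \ref{Exterior} and (ii), every morphism from $Y$ to a preprojective representation is zero. Applying the same lemma to the representation $Y$ attached to $M^*$, we get
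\[ (\ast\ast)\qquad\dim_kM/\Soc^2M=\dim_k\Rad^2M^*\leq\tfrac{r-1}{2}s. \]
Let $Q$ be the quiver obtained from $\Gamma_r$ by adding an arrow $1\to3$. We extend $P$ to a representation $\hat P$ of $Q$ by means of the map $P_1\subseteq M/\Soc M\to M/\Soc^2M$.

We claim that every non-zero summand of $\hat P$ is non-zero at the vertex $3$. Otherwise $X=P'\oplus X'$, where $P'\neq0$ is preprojective and $P'_1\subseteq\Soc^2M/\Soc M$. Since $X_2=\sum_ix_iX_1$, we get $P_2'=\sum_ix_iP_1'\subseteq\Soc M$. Moreover $Y\subseteq X'$, so $\Rad M/\Soc M\subseteq X_1'$. Choose subspaces $F,G\subseteq M$ that map isomorphically onto $P_1'$ and onto a complement of $\Rad M/\Soc M$ in $X_1'$, respectively. Then
\[ M=(F\oplus P_2')\oplus(G\oplus X_2'). \]
The two summands map into $P_1'$ and $X_1'$ modulo $\Soc M$, so both are submodules. The first is non-zero of Loewy length $\leq2$. This contradicts our assumptions on $M$ and proves the claim.

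Now let $(a,b,e)$ be the dimension vector of an indecomposable summand of $\hat P$. By (iii) we have $q(a,b)+e^2-ae\leq1$, and $e\geq1$ gives $q(a,b)\leq ae$. If $a=0$, then $b=0$, because $X_2=\sum_ix_iX_1$. If $a>0$, then $b>\omega a$ by (ii), so $b-\omega^{-1}a>a\sqrt{r^2-4}$. In both cases $b-\omega a\leq e/\sqrt{r^2-4}$. We sum over the summands of $\hat P$ and use $(\ast\ast)$ to obtain
\[ f(P)\leq\frac{(r-1)s}{2\sqrt{r^2-4}}<\frac s2. \]
The last inequality holds since $r\geq 3$.
\end{proof}

\section{Construction of indecomposable modules}

We grade $kE_r$ by $\deg x_i=1$. We first realize the relevant types by graded modules and then glue their direct summands.

\subsection{Multiplication of polynomials}

The following construction iterates the multiplication maps that define the Schwarzenberger bundles.

\begin{Lemma}\label{Polynomials}
Let $\ell\leq p$, $a_\ell\geq1$ and $a_j\geq r-1$ for all $j<\ell$. Then some graded module with the equal kernels property has constant Jordan type $[1]^{a_1}\cdots[\ell]^{a_\ell}$.
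\end{Lemma}

\begin{proof}
For $0\leq n<\ell$ let $M_n\subseteq k[z]$ be the space of polynomials of degree $<a_{\ell-n}+\cdots+a_\ell$, and put $M:=\bigoplus_nM_n$. We let $x_i$ annihilate $M_{\ell-1}$. For $n<\ell-1$ we let $x_i\colon M_n\to M_{n+1}$ be multiplication by $z^{i-1}$, which is possible since $a_{\ell-n-1}\geq r-1$. These operators commute and satisfy $x_i^p=0$.

For $n<\ell-1$, each $x_\alpha$ acts on $M_n$ by a non-zero polynomial and is therefore injective. So $\ker x_\alpha=M_{\ell-1}$. Exactly $a_{\ell-n}$ blocks start in degree $n$, and they have length $\ell-n$.
\end{proof}

\begin{Lemma}\label{Graded}
Every $\lambda\in\SJT$ is the stable constant Jordan type of a graded module.
\end{Lemma}

\begin{proof}
Let $s$ be the smallest index with $a_s<r-1$, and let $s:=p-1$ if there is none. By Lemma \ref{Polynomials}, the blocks of $\lambda$ of length $\leq s$ form the type of a graded module $M'$, possibly zero. If $a_j\neq0$ for some $j>s$, then $a_l\geq r-1$ for all $j<l\leq p-1$, by the definition of $\SJT$. So the same lemma provides a graded module $M''$, possibly zero, of type $\prod_{j>s}[p-j]^{a_j}$. The module $M'\oplus\Omega M''$ has stable type $\lambda$.
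\end{proof}

\subsection{Gluing direct summands}

Indecomposable modules of stable type $[1]^n$ were constructed in \cite[\S 8]{CFP} by Auslander--Reiten theory. We use the Auslander--Reiten formula to add two arbitrary types.

For a module $H$ of constant Jordan type and $1\leq j\leq p-1$, Benson and Pevtsova consider the vector bundles
\[ \cF_j(H):=(\ker\theta\cap\im\theta^{j-1})/(\ker\theta\cap\im\theta^j) \]
and prove that $\cF_j(\Omega^2H)\cong\cF_j(H)(-p)$, see \cite[2.1, 3.3]{BP}.

\begin{Lemma}\label{LocallySplit}
Let $A$ and $B$ have constant Jordan type. For all sufficiently large $n$, every exact sequence $0\to A\to X\to\Omega^{-2n}B\to0$ splits over each $k[x_\alpha]$.
\end{Lemma}

\begin{proof}
The module $H:=\Omega^{-1}\Hom_k(B,A)$ has constant Jordan type. There is an isomorphism
\[ \Ext^1(\Omega^{-2n}B,A)\cong\uHom(k,\Omega^{2n}H) \]
that is compatible with restriction to the Hopf subalgebras $k[x_\alpha]$. So an extension is represented by an element $w\in\Soc\Omega^{2n}H$, which defines a global section of $\ker\theta$.

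The bundle $\ker\theta/\im\theta^{p-1}$ is filtered by the bundles $\cF_j(\Omega^{2n}H)\cong\cF_j(H)(-pn)$ with $j<p$. For large $n$ these have no non-zero global sections. Then $w\in x_\alpha^{p-1}\Omega^{2n}H$ for all $\alpha$. This means that the map $k\to\Omega^{2n}H$ factors through a free $k[x_\alpha]$-module.
\end{proof}

\begin{proposition}\label{Gluing}
Let $(p,r)\neq(2,2)$. If a non-empty type $\lambda$ is the stable constant Jordan type of a graded module, then it is the stable constant Jordan type of an indecomposable module.
\end{proposition}

\begin{proof}
A graded module is indecomposable if and only if it is indecomposable as a graded module \cite[\S 3]{GG}. By induction on the number of summands, it suffices to treat two indecomposable graded modules $A,B$ with non-empty stable constant Jordan types. We have to find an indecomposable graded module whose stable type is the sum of the two.

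In this proof $\uHom$ and $\Ext$ refer to the category of graded modules, and $\langle t\rangle$ raises degrees by $t$. The socle of $kE_r$ lies in degree $r(p-1)$, so the Auslander--Reiten translation is $\tau=\Omega^2\langle-r(p-1)\rangle$. For $n\geq1$ and $t\in\ZZ$ we put
\[ B_{n,t}:=\Omega^{-2n}B\langle pn+t\rangle,\qquad D_{n,t}:=\uHom(A,B_{n,t})\cong\Ext^{2n}\big(k,\Hom_k(A,B)\langle pn+t\rangle\big). \]
The number $\nu:=r(p-1)-p$ is positive, since $(p,r)\neq(2,2)$. For $n\geq 2$ we have $\tau B_{n,t}\cong B_{n-1,t-\nu}$, so the Auslander--Reiten formula gives
\[ \Ext^1(B_{n,t},A)\cong D_{n-1,t-\nu}^*. \]

We now choose $t$ and $n$. Over $k[x_\alpha]$, the module $\Hom_k(A,B)$ has a summand $\Hom_k([i],[j])$ with $i,j<p$, whose dimension is prime to $p$. Hence $\Hom_k(A,B)$ is not injective, and for every $n$ some $D_{n,t}$ is non-zero. The minimal resolution of $k$ is the tensor product of the periodic resolutions over the $k[x_i]$, so its term in degree $2n$ has generators in degrees between $pn-pr$ and $pn$. Consequently $D_{n,t}=0$ for all $t$ outside a finite set that does not depend on $n$.

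There is thus a largest $t_0$ such that $D_{n,t_0}\neq0$ for infinitely many $n$. As $\nu>0$, we find arbitrarily large $n$ such that $B':=B_{n,t_0+\nu}$ satisfies
\[ \Ext^1(B',A)\neq0\qquad\text{and}\qquad\uHom(A,B')=0. \]
Take such an $n$ for which Lemma \ref{LocallySplit} applies, and a non-split sequence $0\to A\to X\to B'\to0$ with class $\zeta$. Then $X$ has constant Jordan type, and its stable type is the sum of those of $A$ and $B$.

It remains to show that $X$ has no non-trivial idempotent in the graded stable category, for then $X$ is the sum of an indecomposable and a projective module. This is a standard argument. Let $g$ be an idempotent. Since $\uHom(A,B')=0$, it extends to an endomorphism $(f,g,f')$ of the triangle $A\to X\to B'\stackrel{\zeta}{\to}A[1]$. As $A$ and $B'$ are indecomposable, there are $\mu,\mu'\in k$ such that $f-\mu$ and $f'-\mu'$ are nilpotent. The operator $\zeta'\mapsto f[1]\zeta'-\zeta'f'$ has the single eigenvalue $\mu-\mu'$ and annihilates $\zeta\neq0$. Hence $\mu=\mu'$. If $\mu\neq0$, then $f$ and $f'$ are invertible, so $g$ is invertible and $g=1$. If $\mu=0$, the same reasoning applies to $1-g$ and gives $g=0$.
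\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
For $(a)$, apply Proposition \ref{Neighbours} to the bundle in Lemma \ref{Subquotients}$(b)$. For $(b)$, apply Proposition \ref{Congruence} to the bundle in Lemma \ref{Subquotients}$(a)$.
\end{proof}

Suslin's conjecture follows from $(a)$ since $r\geq2$. The conjecture of Carlson, Friedlander and Pevtsova is the case $j=2$, $a_2=1$, $a_3=0$ of $(a)$. Rickard's conjecture is the case $a_j=0$ of $(b)$.

\begin{proof}[Proof of Theorem B]
The first assertion follows from Lemma \ref{Graded} and Proposition \ref{Gluing}. It gives $(c)\Rightarrow(b)$, and $(b)\Rightarrow(a)$ is clear. So let $M$ have stable constant Jordan type $\lambda$.

Suppose that $\lambda$ has fewer than $p$ blocks. Let $i<l\leq p-1$ with $a_i,a_l<r-1$. By Theorem A$(b)$ there are multiples $m,m'$ of $p$ with
\[ n_l\leq m'\leq n_{l-1}\leq n_i\leq m\leq n_{i-1}. \]
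Since $n_{i-1}-n_l=a_i+\cdots+a_l<p$, we have $m=m'$. Hence $a_{i+1}+\cdots+a_{l-1}=n_i-n_{l-1}=0$, and $\lambda\in\SJT$.

Suppose that $\lambda=[1]^c[2]^d$. For $p=3$ the condition defining $\SJT$ is empty. For $p\geq5$ it says that $d=0$ or $c\geq r-1$. This holds by Theorem A$(a)$ with $j=2$, because $a_3=0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
For $j<\ell$ we have $1\leq n_j\leq n_j+a_j<p$, so Theorem A$(b)$ forces $a_j\geq r-1$. For the converse, take the module of Lemma \ref{Polynomials} or its dual.
\end{proof}

\begin{proof}[Proof of Theorem D]
Existence is part of Bissinger's theorem. Let $M$ be indecomposable of constant Jordan type $[1]^c[2]^d$. If $d=0$, then $M=k$ and $q(0,1)=1$. If $d\geq1$, and $p$ is odd or $M$ has Loewy length $2$, the inequality is contained in \cite[4.3, 4.4]{Bi}.

So let $p=2$ and let $M$ have Loewy length $\geq3$. For $r=2$ this forces $M\cong kE_2$, and $q(2,2)=0$. For $r\geq3$, Proposition \ref{Tits} gives $d\leq d+c<\omega d$, whence $q(d,d+c)<0$.
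\end{proof}

\begin{Remark}
We close with the limits of these results.
\begin{enumerate}
\item The bound in Theorem A$(a)$ is attained for all $j$ and $r$. Take $\ell=j$ and $a_{j-1}=r-1$ in Lemma \ref{Polynomials}.
\item Let $r=2$ and $p\geq5$. The module $\fm^{p-2}/\fm^{p+1}$ has constant Jordan type $[2]^2[3]^{p-2}$ by \cite[2.4]{CFP}. This type has exactly $p$ blocks and does not lie in $\SJT$. So Theorems B and C fail for types with $p$ blocks. We do not determine which types outside $\SJT$ occur. Nor do we determine the possible numbers of blocks of length $p$ in Theorem B.
\item Let $p=2$. An indecomposable module of constant Jordan type with $c\leq1$ is $kE_r$ or some $\Omega^nk$, by Dade's theorems (see \cite[\S 5]{CFP} and \cite{Be1}). Theorem D therefore completes the list of indecomposable constant Jordan types for $r\leq3$. For $r\geq4$, the range $2\leq c\leq r-2$ is not settled here.
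\end{enumerate}
\end{Remark}

\begin{thebibliography}{99}

\bibitem{Ba} S. Baland, \emph{Modules of constant Jordan type with two non-projective blocks}, J. Algebra 346 (2011).

\bibitem{Be1} D. Benson, \emph{Representations of elementary abelian $p$-groups and vector bundles}, Cambridge Tracts in Mathematics 208, Cambridge University Press, 2016.

\bibitem{Be2} D. Benson, \emph{Modules of constant Jordan type and a conjecture of Rickard}, J. Algebra 398 (2014).

\bibitem{BP} D. Benson and J. Pevtsova, \emph{A realization theorem for modules of constant Jordan type and vector bundles}, Trans. Amer. Math. Soc. 364 (2012); arXiv:1007.3827.

\bibitem{Bi} D. Bissinger, \emph{Indecomposable Jordan types of Loewy length $2$}, arXiv:1903.07523 (2019).

\bibitem{CFP} J. F. Carlson, E. M. Friedlander and J. Pevtsova, \emph{Modules of constant Jordan type}, J. Reine Angew. Math. 614 (2008), 191--234.

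\bibitem{De} P. Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990.

\bibitem{FL} W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981), 271--283.

\bibitem{GG} R. Gordon and E. L. Green, \emph{Graded Artin algebras}, J. Algebra 76 (1982), 111--137.

\bibitem{Ka} V. G. Kac, \emph{Infinite root systems, representations of graphs and invariant theory, II}, J. Algebra 78 (1982), 141--162.

\bibitem{La} R. Lazarsfeld, \emph{Some applications of the theory of positive vector bundles}, Complete Intersections, Lecture Notes in Mathematics 1092, Springer, 1984.

\bibitem{Mi} J. S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\end{thebibliography}
\end{document}
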